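# Random matrix statistics on regular quantum graphs with generic connectivity matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that regular quantum graphs with generic connectivity matrices have the local spectral statistics of the circular unitary ensemble (CUE). The underlying graph is fixed, and may be the complete graph or any dense expander. A single Haar distributed coin is used at all $n$ vertices. The result holds for all but a fraction $\exp(-n^{2-c})$ of the choices of connectivity matrices. It covers all correlation functions, as well as the spacing distribution of an individual propagator. This establishes the behaviour that Severini and Tanner observed numerically on complete graphs.

## 1 Introduction

Quantum graphs are a standard testing ground for the conjecture of Bohigas, Giannoni and Schmit that chaotic systems have random matrix spectral statistics [BGS84, KS97]. Physical derivations, such as [GA04], rely on incommensurate lengths, which supply an independent phase for each edge.

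Severini and Tanner [ST04] proposed that far less is needed. In their *regular quantum graphs* every vertex scatters with the same matrix, the *coin*, and a set of permutations, the *connectivity matrices*, specifies how the channels are joined. They proved that a symmetry common to these permutations splits the spectrum. For a generic choice on the complete graph they found CUE statistics numerically. We will ask

1. *whether generic connectivity matrices do produce CUE statistics in the limit of large graphs*

and

2. *how rare the exceptions are.*

We answer the first question affirmatively, for all dense expanders, and show that the proportion of exceptions is almost exponentially small in the number of arcs.

The closest rigorous result on quantum graphs known to us is due to Maltsev and Osman [MO26]. For the complete graph with $N$ arcs and independent Haar matrices at the vertices, they obtain the variance of linear statistics on scales much larger than $N^{-1/4}$. We use one matrix for all vertices and work on the scale $N^{-1}$ of the level spacing. For adjacency matrices of random regular graphs of fixed degree, bulk universality was recently proved in [OAI26] and [HHW26].

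Our overall plan is that of He, Huang and Wang [HHW26]. An entropy argument in the spirit of Backhausz and Szegedy [BS19] controls the eigenvectors with polynomial precision. This leads to loop equations, which identify the limit by a theorem of Bourgade and Huang [BH26]. Both steps need different tools here. Since the graph is fixed, the connectivity matrices are strongly dependent, and we handle them with a weighted form of the counting bound of Linial and Luria [LL14]. In place of edge switchings, we integrate by parts in the coin along a truncated vector field.

The paper is organised as follows. Section 2 gives the model and the theorem. In Section 3 we compare approximate eigenvectors with matrices having independent entries, and in Section 4 we compute their quartic moments. The spectral statistics are derived in Section 5.

## 2 Regular quantum graphs on dense expanders

Let $G$ be a $d$-regular digraph on $n$ vertices, with loops allowed and with $(0,1)$ adjacency matrix $A$. Let $J_n$ be the all-ones matrix. We fix $0<\gamma\le1$ and assume

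$$d\ge\gamma n,\qquad \|A/d-J_n/n\|_{\rm op}\le n^{-\gamma}.\tag{1}$$

The complete graph $A=J_n$ satisfies (1) with $\gamma=1$. Large loopless complete graphs and Paley graphs satisfy it with $\gamma=1/3$.

A *decomposition* is a tuple $\rho=(\rho_1,\dots,\rho_d)$ of permutation matrices with sum $A$. For $A=J_n$ it is a Latin square. Given a unitary $(d\times d)$ coin $C$, the propagator of [ST04] is

$$S=\Big(\bigoplus_{i=1}^d\rho_i\Big)(C\otimes I_n).$$

Put $N=dn$ and $\alpha=d/n$. We write wave functions as $(d\times n)$ matrices, with $\langle\Psi,\Psi'\rangle=N^{-1}\operatorname{tr}\Psi^*\Psi'$ and the associated norm $\|\cdot\|$. Then

$$S\Psi=R(C\Psi),\qquad (R\Psi)(i,x)=\Psi(i,\rho_i(x)).$$

The projection $\Pi$ that replaces each row by its average commutes with $R$ and $C$. On its range $S$ acts as $C$, which is the trivial symmetry of [ST04]. The remaining $N_0=d(n-1)$ eigenvalues $\lambda_j=e^{\mathrm i\varphi_j}$ belong to $\mathcal H_0=\ker\Pi$. We unfold them to the periodic point process

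$$\mathcal X_n=\{N_0\varphi_j/2\pi+mN_0:\ 1\le j\le N_0,\ m\in\mathbb Z\}.$$

Let $\mathcal X$ be the determinantal process with kernel $\sin\pi(x-y)/\pi(x-y)$, the scaling limit of the CUE. A *local observable* is a function of the points in a bounded interval which is bounded by a polynomial in their number and is almost surely continuous at $\mathcal X$.

**Theorem 1.** *Let $G$ run through digraphs satisfying (1), with $n\to\infty$. There are sets $\mathcal R_n$, containing all but a fraction $\exp(-n^{2-\gamma/50})$ of the decompositions of $G$, with the following property. Choose any $\rho\in\mathcal R_n$ for each $n$, and let $C$ be Haar distributed on $U(d)$. Then, for every local observable $f$,*

*(a) $\mathbb Ef(\mathcal X_n)\to\mathbb Ef(\mathcal X)$;*

*(b) $N_0^{-1}\int_0^{N_0}f(\mathcal X_n-u)\,du\to\mathbb Ef(\mathcal X)$ in probability.*

Part (a) gives convergence in distribution and vague convergence of all correlation measures. Part (b) concerns a single propagator. Taking for $f$ the number of points in $[0,1]$ whose next neighbour lies within distance $s$, we see that its spacing distribution converges to that of the CUE.

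**Remark:** In [ST04] the coin is $C=D(k)\sigma$, where $\sigma$ is drawn from the CUE and the diagonal matrix $D(k)$ contains the $d$ arc lengths. This coin is Haar distributed for any lengths and any wave number $k$. The theorem therefore applies even if all arcs have the same length. Restoring the $d$ eigenvalues of $C$ changes neither the limiting process nor the spacing distribution.

**Remark:** Exceptions exist. If the $\rho_i$ form the regular representation of a non-abelian group, each $m$-dimensional irreducible representation contributes a sub-spectrum $m$ times [ST04]. At least half of the levels are then degenerate.

Below, $n$ is large and $c,K$ are positive constants which may change from line to line. We write $X\approx Y$ if $X-Y$ has modulus or norm at most $n^{-c}$. A probability is *overwhelming* if it is at least $1-e^{-c\log^2n}$. We set

$$\theta=n^{-\gamma/200}.$$

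## 3 Generic connectivity matrices

### 3.1 Counting decompositions

The first proposition adds weights to the random ordering argument of [LL14].

**Proposition 2.** *Let $0\le w(i,x,y)\le1$ and $\bar w(i,x)=d^{-1}\sum_yA_{xy}w(i,x,y)$. For a uniformly random decomposition and any $\delta>0$,*

$$\mathbb E_\rho\prod_{i,x}w(i,x,\rho_i(x))\le e^{\pi N/\sqrt{\delta d}}\prod_{i,x}\big(\delta+\bar w(i,x)\big).$$

**Proof.** Let $Z_w$ be the sum of the product on the left over all decompositions. We may assume $Z_w>0$. Draw $\rho$ with probability proportional to this product, so that

$$\log Z_w=H(\rho)+\sum_{i,x}\mathbb E\log w(i,x,\rho_i(x)),$$

where $H$ is the entropy.

Give the cells $(i,x)$ independent uniform times in $[0,1]$, and reveal the values $\rho_i(x)$ in decreasing order of time. An out-neighbour $y$ of $x$ is *available* for $(i,x)$ if it has not yet been revealed as a value $\rho_j(x)$ or $\rho_i(x')$. The chain rule and Gibbs' inequality give

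$$\log Z_w\le\sum_{i,x}\mathbb E\log\sum_{y\ \text{available}}w(i,x,y).$$

Fix $\rho$ and the time $t$ of $(i,x)$. Each out-neighbour $y\ne\rho_i(x)$ can be blocked by exactly two other cells, so it is available with probability $t^2$. Put $L=d(\delta+\bar w(i,x))$. By Jensen's inequality the term $(i,x)$ is at most

$$\int_0^1\log(1+Lt^2)\,dt\le\log L-2+\pi/\sqrt L .$$

By the Egorychev–Falikman theorem [LW01], a $k$-regular bipartite graph on $n+n$ vertices has at least $n!(k/n)^n$ perfect matchings. There are thus at least $\prod_{k=1}^dn!(k/n)^n\ge(d/e^2)^N$ decompositions. Dividing $Z_w$ by this number proves the claim. ∎

### 3.2 Properties of the coin

**Proposition 3.** *For every decomposition, the following hold with overwhelming probability.*

*(C1) For every $k$, each submatrix of $C$ with at most $k$ rows and $k$ columns has operator norm at most $\sqrt{k/d}\,\log n$.*

*(C2) For all $a\in[-1,1]^d$, with mean $\bar a$, we have $d^{-1}\sum_i\big|\sum_j|C_{ij}|^2a_j-\bar a\big|\le n^{-1/4}$.*

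*(C3) For all $n$-th roots of unity $\mu$, we have $\log\det(|1-\bar\mu S|^2+\theta^6)\le2N\theta^3$.*

**Proof.** A function on $U(d)$ which is $L$-Lipschitz in the Hilbert–Schmidt metric exceeds its mean by $t$ with probability at most $e^{-cdt^2/L^2}$ [MM13].

For (C1), apply this to $\operatorname{Re}u^*Cv$, with $u,v$ in $1/4$-nets of the unit spheres on the chosen rows and columns. The failure probability is at most $\sum_kd^{2k}9^{4k}e^{-ck\log^2n}$.

For (C2), let $D_a,D_b$ be diagonal sign matrices. The function $d^{-1}\operatorname{tr}(D_bCD_aC^*)$ has mean $\bar a\bar b$ and $L=2/\sqrt d$. Take a union bound over the $4^d$ choices and use convexity in $a$.

For (C3), the function $\log(|1-u|^2+\theta^6)$ is $\theta^{-3}$-Lipschitz, and its mean over the unit circle is $2\operatorname{arsinh}(\theta^3/2)\le\theta^3$. The law of $S$ is invariant under multiplication by a phase, so the log-determinant has mean at most $N\theta^3$. By the Hoffman–Wielandt inequality, $L\le\sqrt{Nn}\,\theta^{-3}$. The failure probability is at most $ne^{-cd^2\theta^{12}}$. ∎

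### 3.3 Matrices with independent entries

We treat two wave functions at a time. A *pair* $X=(X_1,X_2)$ is a $(d\times n)$ array with entries in $\mathbb C^2$, and $\|X\|^2=\|X_1\|^2+\|X_2\|^2$. Define

$$\Sigma_i(X)=\frac1n\sum_xX(i,x)X(i,x)^*,\qquad\Sigma(X)=\frac1d\sum_i\Sigma_i(X),$$

$$P(X)=\frac{\operatorname{tr}(X_1X_1^*X_2X_2^*)}{dn^2},\qquad Q(X)=\frac{\operatorname{tr}(X_1^*X_1X_2^*X_2)}{dn^2}.$$

By the Cauchy–Schwarz inequality,

$$\frac1d\sum_i|\Sigma_i(X)-\Sigma_i(X')|\le(\|X\|+\|X'\|)\,\|X-X'\|.\tag{2}$$

Let $X^{[t]}$ be obtained from $X$ by setting the entries of modulus greater than $t$ to zero. Put $t=\theta^{-1/4}$ and $\ell=\log^4n$. We call a pair $W$ *typical* if it has the following two properties, which involve $C$ but not $\rho$.

(T1) All entries of $C(1-\Pi)W^{[t]}$ have modulus at most $(1+\|W^{[t]}\|)\log^3n$.

(T2) Both components of $V=(1-\Pi)W^{[\ell]}$ have operator norm at most $\sqrt n\log^5n$. Moreover, with $\Sigma_i=\Sigma_i(V)$ and $\Sigma=\Sigma(V)$, the following hold with errors at most $n^{-1/5}$:

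$$\frac1d\sum_i|\Sigma_i(CV)-\Sigma|\approx0,$$

$$P(V)\approx\frac1d\sum_i\Sigma_i^{11}\Sigma_i^{22}+\alpha|\Sigma^{12}|^2,\qquad Q(V)\approx\alpha\Sigma^{11}\Sigma^{22}+\frac1d\sum_i|\Sigma_i^{12}|^2 .$$

**Proposition 4.** *Assume (C1) and (C2). Let $W$ have independent entries, identically distributed within each row. Then $W$ is typical with probability at least $1/2$, whatever the row distributions are.*

**Proof.** We show that each requirement fails with probability $o(1)$, uniformly in the distributions.

Let $V^0=W^{[t]}-\mathbb EW^{[t]}$ and $m=\mathbb E\|W^{[t]}\|^2$. By (C1) with $k=1$, an entry of $CV^0$ is a sum of independent centred terms of modulus at most $1$, with total variance at most $m\log^2n$. Bernstein's inequality bounds all entries by $\sqrt{1+m}\,\log^2n$ with overwhelming probability. Applying $1-\Pi$ at most doubles this bound and gives $C(1-\Pi)W^{[t]}$. Chebyshev's inequality gives $m\le\|W^{[t]}\|^2+1$ with probability $1-o(1)$, and (T1) follows.

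Now let $V^0=W^{[\ell]}-\mathbb EW^{[\ell]}$, so that $V=(1-\Pi)V^0$. The entries of $V^0$ are independent, centred and bounded by $2\ell$. Its components, and hence those of $V$, have operator norm at most $K\ell\sqrt n$ with probability $1-o(1)$ [V18, Theorem 4.4.5]. Since $\mathbb E\|V-V^0\|^2\le K\ell^2/n$, Hölder's inequality and (2) reduce the remaining claims to the same claims for $V^0$, with errors $o(n^{-1/5})$.

The columns of $V^0$ are independent, and the entries of $CV^0$ have fourth moments $O(\ell^4)$. Hence $\Sigma_i(V^0)$ and $\Sigma_i(CV^0)$ have standard deviations $O(\ell^2n^{-1/2})$. Also

$$\mathbb E\Sigma_i(CV^0)=\sum_j|C_{ij}|^2\,\mathbb E\Sigma_j(V^0),$$

so (C2) gives the first claim.

Both $P$ and $Q$ are sums over the rectangles of cells $(i,x),(i,y),(j,x),(j,y)$. A term has mean zero unless $i=j$ or $x=y$. These two cases give the two terms in each formula, with $\mathbb E\Sigma_i$ in place of $\Sigma_i$ and with error $O(\ell^4/n)$. Two rectangles have non-zero covariance only if they share a cell and every cell occurs at least twice. There are $O(n^4)$ such pairs, so the variances are $O(\ell^8n^{-2})$. ∎

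### 3.4 Comparison with approximate eigenvectors

For unit complex numbers $\mu_1,\mu_2$, let $\Lambda=\operatorname{diag}(\mu_1,\mu_2)$ act on the two components of a pair, and put $T=\Lambda^*S$. The next proposition defines the sets $\mathcal R_n$. The idea of adding Gaussian noise to an eigenvector in order to count it is taken from [BS19, HHW26].

**Proposition 5.** *There is a set $\mathcal R_n$ of the size stated in Theorem 1 such that, for each $\rho\in\mathcal R_n$, with overwhelming probability (C1) and the following statement hold. Let $\mu_1,\mu_2$ be $n$-th roots of unity, and let $\Psi$ be a pair with $\|\Psi\|\le1$ and $\|T\Psi-\Psi\|\le\theta^6$. Then there are a typical $W$ and a set $D$ of at most $\theta N$ cells with*

$$\|(\Psi-W)1_{D^c}\|\le2\theta.\tag{3}$$

**Proof.** Fix $\mu_1,\mu_2$ and a coin satisfying (C1) and (C2). Let $\mathcal B$ be the set of pairs $\xi$ with $\|\xi\|\le2$ which differ from every typical pair in more than $\theta N$ cells. With the Gaussian density $\chi(u)=\pi^{-2}\theta^{-16}e^{-|u|^2/\theta^8}$ on $\mathbb C^2$, put

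$$Z=\int_{\mathcal B}\prod_{i,x}\chi\big((\xi-T\xi)(i,x)\big)\,d\xi .$$

We show that a counterexample makes $Z$ large, whereas $\mathbb E_\rho Z$ is small.

*Lower bound.* Suppose that (C3) holds and that some $\Psi$ violates the conclusion. Then $\Psi+\zeta\in\mathcal B$ whenever $\|\zeta\|\le2\theta$. Averaging over $\pm\zeta$ and inserting the factor $e^{-N\|\zeta\|^2/\theta^2}\le1$, we obtain

$$Z\ge e^{-N\theta^4}(\pi\theta^8)^{-2N}\int_{\|\zeta\|\le2\theta}\exp\Big(-\frac N{\theta^8}\big\langle\zeta,(|1-T|^2+\theta^6)\zeta\big\rangle\Big)\,d\zeta .$$

Under this Gaussian weight, $\|\zeta\|^2$ has mean at most $2\theta^2$. The ball therefore carries at least half of the full integral, and

$$Z\ge\tfrac12e^{-N\theta^4}\det(|1-T|^2+\theta^6)^{-1}\ge e^{-5N\theta^3}.\tag{4}$$

*Upper bound.* Fix $\xi\in\mathcal B$ and put $\eta=\Lambda^*C\xi$, so that $(T\xi)(i,x)=\eta(i,\rho_i(x))$. Define

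$$f_{ix}(u)=\frac1d\sum_yA_{xy}\,\chi(u-\eta(i,y)),\qquad f_i(u)=\frac1n\sum_y\chi(u-\eta(i,y)).$$

Apply Proposition 2 to the weights $\chi/\chi(0)$, with $\delta=\theta^{30}$. It bounds the average of the integrand of $Z$ by

$$e^{N\theta^4}\prod_{i,x}\big(\theta^{14}+f_{ix}(\xi(i,x))\big).\tag{5}$$

All $f_{ix}$ and $f_i$ lie in the class $\mathcal F$ of probability densities which are bounded by $\theta^{-16}$ and are $\theta^{-20}$-Lipschitz. Take a $\theta^{34}$-net of the ball $|u|\le\theta^{-2}$ with at most $K\theta^{-144}$ points. Rounding the values on this net to multiples of $\theta^{14}$ yields a fixed subset $\mathcal F_0\subset\mathcal F$, of size at most $\exp(\theta^{-145})$, which approximates every member of $\mathcal F$ to within $3\theta^{14}$ on the ball. Let $f_i^0\in\mathcal F_0$ approximate $f_i$.

By (1), for all $i$ and $u$,

$$\sum_x|f_{ix}(u)-f_i(u)|^2\le n^{1-2\gamma}\theta^{-32}=n\theta^{368}.$$

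Apply this at the points of the net. It follows that, for all but $N\theta^4$ cells, $f_{ix}\le f_i+3\theta^{14}$ throughout the ball. In addition, at most $4N\theta^4$ entries of $\xi$ lie outside the ball.

Let $f_*$ be the probability density proportional to $(1+|u|)^{-5}$. On the ball, $\theta^3f_*\ge7\theta^{14}$. Hence, for all but $5N\theta^4$ cells,

$$\theta^{14}+f_{ix}(\xi(i,x))\le(f_i^0+\theta^3f_*)(\xi(i,x)).$$

For the remaining cells this holds with an extra factor $n^K$, because $|\xi(i,x)|\le2\sqrt N$.

There are at most $\exp(d\theta^{-145})\le e^{N\theta^4}$ tuples $(f_i^0)$. Summing over them and integrating (5) gives

$$\mathbb E_\rho Z\le e^{2N\theta^3}\max\mathbb P(W\in\mathcal B).$$

Here $W$ has independent entries, with density $(f_i^0+\theta^3f_*)/(1+\theta^3)$ in row $i$, and the maximum is over the tuples.

In a product of $N$ probability spaces, the points at Hamming distance more than $u$ from a set of measure at least $1/2$ have measure at most $2e^{-u^2/4N}$ [T95]. By Proposition 4,

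$$\mathbb E_\rho Z\le2\exp(2N\theta^3-N\theta^2/4).\tag{6}$$

*Conclusion.* Combine (4) and (6), sum over the $n^2$ choices of $\mu_1,\mu_2$, and integrate over $C$. The joint probability that (C1)–(C3) hold while the conclusion fails is at most $e^{-N\theta^2/5}$.

Let $\mathcal R_n$ consist of those $\rho$ for which this event has conditional probability at most $e^{-N\theta^2/10}$. By Markov's inequality, the proportion of other decompositions is at most $e^{-N\theta^2/10}\le\exp(-n^{2-\gamma/50})$. Proposition 3 completes the proof. ∎

## 4 The structure of approximate eigenvectors

Estimate (3) leaves open the possibility that $\Psi$ has much of its norm on a few cells. We exclude this by a deterministic argument.

**Proposition 6.** *Assume (C1). If a pair $U$ with $\|U\|\le1$ has at most $5\sqrt\theta N$ non-zero entries and $TU\approx U$, then $U\approx0$.*

**Proof.** Put $\beta=\theta^{1/4}$. Call a pair *thin* if each column has at most $10\beta n$ non-zero entries. Applying (C1) column by column gives

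$$|\langle X,CY\rangle|\le n^{-c}\|X\|\,\|Y\|\qquad\text{for thin }X,Y.\tag{7}$$

Let $\mathcal V$ be the set of columns in which $U$ or $R^{-1}U$ has more than $\beta d$ non-zero entries. Then $|\mathcal V|\le10\beta n$. Write $U=U'+U''$, where $U'$ is the part on the columns $\mathcal V$.

We have $R^{-1}U\approx\Lambda^*CU$. Restricting this to the columns outside $\mathcal V$ shows that $CU''$ is close to a thin pair. Since $U''$ is thin, (7) gives $U''\approx0$. Therefore $T^2U'\approx U'$, and

$$\|U'\|^2\approx\langle U',T^2U'\rangle=\langle R^{-1}U',\,C\,\Lambda^{*2}RCU'\rangle .$$

Both $U'$ and $CU'$ are supported on the columns $\mathcal V$. As $G$ has no multiple arcs, $R^{-1}U'$ and $RCU'$ have at most $|\mathcal V|$ non-zero entries per column. A second application of (7) gives $U'\approx0$. ∎

**Proposition 7.** *On the event of Proposition 5 the following holds. For $a=1,2$, let $\Psi_a\in\mathcal H_0$ satisfy $\|\Psi_a\|\le1$ and $\|S\Psi_a-\mu_a\Psi_a\|\le n^{-1/2}$, where $|\mu_a|=1$. Then there is a pair $V\approx\Psi$ with $\|V_a\|_{\rm op}\le\sqrt n\log^6n$ and*

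$$P(V)\approx\|\Psi_1\|^2\|\Psi_2\|^2+\alpha|\langle\Psi_1,\Psi_2\rangle|^2,$$

$$Q(V)\approx\alpha\|\Psi_1\|^2\|\Psi_2\|^2+|\langle\Psi_1,\Psi_2\rangle|^2 .$$

**Proof.** Divide $\Psi$ by $\sqrt2$ and round each $\mu_a$ to an $n$-th root of unity. Let $W$ and $D$ be as in (3).

Put $E=D\cup\{|W|>t\}$ and $U=\Psi1_E$. By (3), $|E|\le(\theta+4t^{-2})N\le5\sqrt\theta N$. Since $\|W^{[t]}1_D\|\le\theta^{1/4}$, we have $\Psi-U\approx W^{[t]}$, and in particular $\|W^{[t]}\|\le2$. Applying $1-\Pi$ gives

$$\Psi\approx V'+(1-\Pi)U,\qquad V'=(1-\Pi)W^{[t]}.$$

By (T1), the entries of $TV'$ are bounded by $3\log^3n$. As $U$ is supported on $E$, this implies $\langle U,TV'\rangle\approx0$. Consequently

$$\|U\|^2=\langle U,\Psi\rangle\approx\langle U,T\Psi\rangle\approx\langle U,T(1-\Pi)U\rangle .$$

The operator $T(1-\Pi)$ is a contraction, so $T(1-\Pi)U\approx U$. Applying $\Pi$ shows that $\Pi U\approx0$, and thus $TU\approx U$. Proposition 6 gives $U\approx0$. Hence $\Psi\approx T\Psi\approx TV'$.

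We can now lower the truncation level. The entries of $TV'$ are at most $\ell/2$ in modulus, so $|TV'-W^{[\ell]}|\le|TV'-W|$ in every cell. Use this with (3) outside $D$, and use the bound $2\ell$ on $D$. We obtain $\Psi\approx W^{[\ell]}$, and therefore

$$\Psi\approx V:=(1-\Pi)W^{[\ell]}.$$

Since $R$ permutes entries within rows, $\Sigma_i(TV)=\Lambda^*\Sigma_i(CV)\Lambda$. By $V\approx TV$, (2) and (T2), the matrices $\Sigma_i(V)$ are within $n^{-c}$ of one fixed matrix, on average over $i$. It follows that

$$\frac1d\sum_i|\Sigma_i(V)-\Sigma(V)|\approx0 .$$

Their entries are $O(\ell^2)$, and $\Sigma(V)\approx\Sigma(\Psi)$. Inserting these facts into (T2) and multiplying $V$ by $\sqrt2$ proves the claim. ∎

## 5 Spectral statistics

Fix $\rho\in\mathcal R_n$ and restrict $S$ to $\mathcal H_0$, with orthonormal eigenvectors $\Psi_j$. For $|z|<1$ put

$$h_j(z)=\frac{1+z\lambda_j}{1-z\lambda_j},\qquad F(z)=\frac1{N_0}\sum_jh_j(z).$$

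Let $\nu$ be the number of eigenphases in an arc of length $2\pi/N_0$. By phase invariance, its law does not depend on the arc. For a polynomial $\Phi$ in values of $F$ and $\bar F$, write $\partial_j=\partial/\partial\varphi_j$ and define

$$\mathcal L_\Phi(z)=\mathbb E\Big[\frac{\mathrm i}2\big(F(z)^2-1\big)\Phi+\frac1{N_0^2}\sum_jh_j(z)\,\partial_j\Phi\Big].$$

The loop equations of the CUE state that this expression vanishes. We show that it is small for regular quantum graphs.

### 5.1 Integration by parts in the coin

**Proposition 8.** *Fix $0<a<b$ and $p\ge0$. Let $\Phi$ be a product of $p$ factors of the form $F(z')$ or $\overline{F(z')}$. Uniformly for $z$ and all $z'$ in the annulus $a\le N_0(1-|z|)\le b$,*

$$|\mathcal L_\Phi(z)|\le n^{-c}\big(1+\mathbb E\nu^{p+2}\big).$$

**Proof.** We treat the real and imaginary parts of $\Phi$ separately, and so take $\Phi$ real. We first bound $\operatorname{Re}\mathcal L_\Phi(z)$ on the circle $N_0(1-|z|)=a/2$.

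*The vector field.* For a Hermitian $(d\times d)$ matrix $H$, let $\partial_H$ be the derivative along $C\mapsto Ce^{\mathrm itH}$. Then

$$\partial_HS=\mathrm iSH,\qquad\partial_H\Phi=\sum_j\langle\Psi_j,H\Psi_j\rangle\,\partial_j\Phi .$$

Let $(H_r)$ be a basis of the Hermitian matrices, orthonormal for the trace. For a smooth Hermitian matrix function $X(C)$, invariance of Haar measure gives

$$\mathbb E[\Phi\operatorname{div}X+\partial_X\Phi]=0,\qquad\operatorname{div}X=\sum_r\operatorname{tr}(H_r\,\partial_{H_r}X).\tag{8}$$

Let $g$ be uniform on the unit sphere of $\mathcal H_0$ and independent of $C$. Set

$$\xi=\sqrt{1-|z|^2}\,(1-zS)^{-1}g,\qquad\xi_j=\langle\Psi_j,\xi\rangle,\qquad\kappa=1+\|\xi\|^2 .$$

Then

$$\mathbb E_g|\xi_j|^2=\frac{\operatorname{Re}h_j}{N_0},\qquad\partial_H\xi=\frac{\mathrm i}2\sum_j(h_j-1)\langle\Psi_j,H\xi\rangle\Psi_j .\tag{9}$$

The vector $u=\xi/\sqrt\kappa$ has norm at most $1$, and $\|Su-(\bar z/|z|)u\|\le KN^{-1/2}$. Proposition 7 thus applies to each pair $(u,\Psi_j)$. Let $\delta=n^{-c}$ bound the errors in that proposition, and put $\varepsilon=\sqrt\delta$. We choose

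$$Y=\xi\xi^*/n,\qquad M=(1+\varepsilon Y/\kappa)^{-1},\qquad X=MY-\|\xi\|^2I_d .$$

The factor $M$ is needed because Proposition 7 does not bound the largest singular values of $\xi$.

With $B=\varepsilon(MY/\kappa)^2$, differentiation gives

$$\partial_HX=M(\partial_HY)M+(\partial_H\kappa)(B-I_d).$$

By (9), $\partial_{I_d}\kappa=-\sum_j|\xi_j|^2\operatorname{Im}h_j$. Using (9) again, together with $\sum_r\operatorname{tr}(H_rZ)\operatorname{tr}(H_rZ')=\operatorname{tr}(ZZ')$, we obtain the exact identities

$$\operatorname{div}X=-\sum_j(q_j-|\xi_j|^2)\operatorname{Im}h_j+\partial_B\kappa,\qquad\langle\Psi_j,X\Psi_j\rangle=p_j-\|\xi\|^2,\tag{10}$$

where

$$p_j=\frac{\operatorname{tr}(M\xi\xi^*\Psi_j\Psi_j^*)}{dn^2},\qquad q_j=\frac{\operatorname{tr}(\xi^*M\xi\,\Psi_j^*M\Psi_j)}{dn^2}.$$

*Evaluation of the traces.* We work on the event of Proposition 5, and let $V$ approximate $(u,\Psi_j)$ as in Proposition 7. In $p_j/\kappa$ and $q_j/\kappa$ we make three replacements, in this order.

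1. Replace $\Psi_j$ by $V_2$. The matrices $Muu^*/n$ and $u^*Mu/n$ have operator norm at most $1/\varepsilon$, so the error is $O(\delta/\varepsilon)$.
2. Replace $u$ by $V_1$, keeping $M$ fixed. Since $0\le M\le1$, the error is $O(\delta\log^{12}n)$.
3. Replace $M$ by $I_d$. Since $d^{-1}\operatorname{tr}(1-M)\le\varepsilon$, the error is $O(\varepsilon\log^{24}n)$.

We are left with $P(V)$ and $Q(V)$. Thus, uniformly in $j$,

$$p_j=\|\xi\|^2+\alpha|\xi_j|^2+O(n^{-c}\kappa),\qquad q_j=\alpha\|\xi\|^2+|\xi_j|^2+O(n^{-c}\kappa).\tag{11}$$

It remains to bound $\partial_B\kappa$. In terms of the eigenvalues $y$ of $uu^*/n$,

$$\|Bu\|^2=\frac1d\sum_y\frac{\varepsilon^2y^5}{(1+\varepsilon y)^4}.$$

The eigenvalues $y\le4\log^{12}n$ contribute $O(\varepsilon^2\log^{60}n)$. By Mirsky's inequality for the singular values of $u$ and $V_1$, the larger ones satisfy $d^{-1}\sum y\le4\delta^2$, so they contribute at most $4\delta^2/\varepsilon^2$. Hence $Bu\approx0$, and (9) gives

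$$|\partial_B\kappa|\le n^{-c}\kappa\max_j|h_j-1|.\tag{12}$$

Outside the event of Proposition 5, all terms are bounded by a fixed power of $n$, so their contribution to (8) is negligible. Insert (10)–(12) into (8), average over $g$ and divide by $\alpha N_0$. The main terms are

$$\mathbb E\Big[-\Phi\operatorname{Re}F\operatorname{Im}F+N_0^{-2}\sum_j\operatorname{Re}h_j\,\partial_j\Phi\Big]=\operatorname{Re}\mathcal L_\Phi(z).$$

With $m(z)=N_0^{-1}\sum_j(1+|h_j(z)|)$, we conclude that

$$|\operatorname{Re}\mathcal L_\Phi(z)|\le n^{-c}\Big(1+\mathbb E\Big[m(z)\Big(m(z)|\Phi|+\frac1{N_0}\sum_j|\partial_j\Phi|\Big)\Big]\Big).\tag{13}$$

*Conclusion.* Direct differentiation gives

$$\frac1{N_0}\sum_j|\partial_jF(z')|\le\frac{2\operatorname{Re}F(z')}{N_0(1-|z'|^2)}\le K\operatorname{Re}F(z').\tag{14}$$

The integrand in (13) is therefore bounded by a sum of products of at most $p+2$ values of $m$.

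Divide the circle into $N_0$ equal arcs. On the $l$-th arc from $\bar z/|z|$ we have $1+|h_j(z)|\le KN_0/(1+l)$. Minkowski's inequality gives $\|m(z)\|_{L^q}\le K\|\nu\|_{L^q}\log n$, and the same holds at each $z'$. By Hölder's inequality, the claimed bound holds for $\operatorname{Re}\mathcal L_\Phi$ on the circle $N_0(1-|z|)=a/2$.

Finally, $\mathcal L_\Phi$ is analytic in the unit disc, and $\mathcal L_\Phi(0)=N_0^{-2}\mathbb E\sum_j\partial_j\Phi=0$ by phase invariance. The Schwarz integral formula recovers $\mathcal L_\Phi$ in the annulus from its real part on that circle, at the cost of a factor $O(\log n)$. ∎

### 5.2 Identification of the limit

We use the following special case of [BH26, Theorem 1.9], with $\beta=2$. Let $s=s_n$ be random Nevanlinna functions whose representing measures are locally finite point configurations. Extend them by $s(\bar w)=\overline{s(w)}$, and assume that their values have finite moments of all orders. Suppose that for every $p\ge1$, uniformly on compact subsets of $\mathbb C\setminus\mathbb R$,

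$$\mathbb E\Big[(s(w_1)^2+1)\prod_{l=2}^ps(w_l)+\sum_{l=2}^p\partial_{w_l}\frac{s(w_1)-s(w_l)}{w_1-w_l}\prod_{l'\ne1,l}s(w_{l'})\Big]\to0.\tag{15}$$

Then the configurations converge in distribution to the sine process of intensity $1/\pi$.

**Proof of Theorem 1.** We first bound the moments of $F=F(z)$ in the annulus of Proposition 8. There $\nu\le K\operatorname{Re}F$ for the arc centred at $\bar z/|z|$, and $|h_j|\le KN_0$. Apply the proposition to the monomials of

$$\Phi=\overline{(F^2-1)}\,|F^2-1|^{2q-2},$$

which has degree $4q-2$. Together with (14), this gives

$$\mathbb E|F^2-1|^{2q}\le K\,\mathbb E(1+|F|)^{4q-2}+n^{-c}\big(1+\mathbb E|F|^{4q}\big).$$

All terms are finite for each $n$, so $\mathbb E|F|^{4q}\le K$. Every moment of $F$ and of $\nu$ is thus bounded uniformly in $n$, and Proposition 8 now says that $\mathcal L_\Phi(z)\to0$.

Put $x_j=-N_0\varphi_j/2$ and

$$c_j(w)=\frac1{N_0}\cot\frac{x_j-w}{N_0},\qquad s(w)=\sum_jc_j(w).$$

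This is a Nevanlinna function whose representing measure is the configuration $-\pi\mathcal X_n$. For $\operatorname{Im}w>0$ and $z=e^{2\mathrm iw/N_0}$ we have $s(w)=\mathrm iF(z)$ and

$$2\mathrm i\,\mathcal L_\Phi(z)=\mathbb E\Big[(s(w)^2+1)\Phi-\sum_jc_j(w)\,\partial_{x_j}\Phi\Big].$$

Take $w=w_1$ and $\Phi=\prod_{l=2}^ps(w_l)$. We have $\partial_{x_j}s(w')=-\partial_{w'}c_j(w')$, and the addition formula for the cotangent gives

$$\sum_jc_j(w)c_j(w')=\frac{s(w)-s(w')}{N_0}\cot\frac{w-w'}{N_0}-\frac1{N_0}.$$

The function $N_0^{-1}\cot(v/N_0)-1/v$ and its derivative are $O(N_0^{-2})$ on compact sets. With the moment bounds, this proves (15) for $\operatorname{Im}w_1>0$. The other half-plane follows by complex conjugation.

The sine process is invariant under reflection, so $\mathcal X_n\to\mathcal X$ in distribution. The moment bounds for $\nu$ give uniform integrability of local observables, which proves (a).

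For (b), periodicity and stationarity of $\mathcal X_n$ imply, for every $L>0$,

$$\mathbb E\Big|\frac1{N_0}\int_0^{N_0}f(\mathcal X_n-u)\,du-\mathbb Ef(\mathcal X)\Big|\le\mathbb E\Big|\frac1L\int_0^Lf(\mathcal X_n-u)\,du-\mathbb Ef(\mathcal X)\Big| .$$

By (a), the right side converges to the same expression with $\mathcal X$ in place of $\mathcal X_n$. This tends to zero as $L\to\infty$, since the sine process is ergodic under translations [So00]. ∎

## 6 Conclusions

On the complete graph, and on every dense expander, generic connectivity matrices give CUE statistics on the scale of the level spacing. Neither incommensurate lengths nor differences between the vertex scattering matrices are required. The connectivity matrices make every approximate eigenvector in $\mathcal H_0$ resemble a matrix with independent entries. A variation of the common coin then moves the levels as it would in the CUE.

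The proof needs a large degree and a random coin. It does not cover the binary de Bruijn graphs also studied numerically in [ST04], and it does not exhibit an explicit member of $\mathcal R_n$.
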